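# The sub-packetization exponent of MSR codes, linear and nonlinear

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimum storage regenerating (MSR) codes with $k$ data nodes and $r$ parity nodes can be built with sub-packetization about $r^{k/(r+1)}$, and this is conjectured to be optimal. The best known lower bound is about $e^{k/(2r)}$, and it applies only to linear codes. We prove that every linear MSR code has sub-packetization at least $r^{(k-1)/(2r)}$, and at least $r^{(1-o(1))(k-1)/r}$ as $r\to\infty$, uniformly in $k$. The second bound proves the conjecture asymptotically, with the correct leading constant. We also prove a bound of the optimal order $r^{\Omega(k/r)}$ for arbitrary codes with arbitrary repair functions.

## 1. Introduction

Let $\Sigma$ be a finite alphabet with $|\Sigma|\ge2$, and let $k\ge2$ and $r=n-k\ge2$. A code $\mathcal C\subseteq\Sigma^n$ is an $(n,k)$ *MDS code* if it projects bijectively onto every set of $k$ coordinates. A *repair scheme* for node $i$ consists of functions $h_{ji}$ on $\Sigma$, for $j\ne i$, such that the messages $h_{ji}(c_j)$ determine $c_i$ for all $c\in\mathcal C$. The cut-set bound [8] states that
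$$\sum_{j\ne i}\log|h_{ji}(\Sigma)|\ \ge\ \frac{n-1}{r}\log|\Sigma|.$$
We call $\mathcal C$ an *MSR code* if equality is attained for each of the first $k$ nodes. Our lower bounds therefore also cover codes that repair all $n$ nodes optimally.

The MSR code is *linear with sub-packetization $\ell$* if $\Sigma=\mathbb F^\ell$ for a finite field $\mathbb F$, and both $\mathcal C$ and the $h_{ji}$ are $\mathbb F$-linear.

### Previous work

Wang, Tamo and Bruck [16] constructed linear MSR codes with $\ell=r^{\lceil k/(r+1)\rceil}$. With optimal repair of all nodes, $\ell=r^{\lceil n/(r+1)\rceil}$ is achievable [13]. Tamo, Wang and Bruck [14] conjectured that the first construction is optimal. In the form stated by Alrabiah and Guruswami [2], the conjecture is
$$k\le (r+1)\log_r\ell+O(1).$$

For optimal-access codes, whose helpers send unprocessed symbols, the least $\ell$ is essentially known [14, 4]. For general linear codes, Goparaju, Tamo and Calderbank [10] proved $\ell\ge 2^{\Omega(\sqrt{k/r})}$. The best known bound is due to Alrabiah and Guruswami [2], with the constant also obtained by Balaji, Vajha and Kumar [4]:
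$$\ell\ \ge\ \Big(\frac{r^2}{r^2-r+1}\Big)^{(k-1)/2}.$$
The right side is less than $e^{(k-1)/(2r)}$. A factor of order $\log r$ in the exponent therefore remained open, as noted in [2]. For codes of fixed rate the bound is only a constant.

Guruswami and Wootters [11] asked how much nonlinear repair can help. This has been studied for Reed–Solomon codes [7, 12]. We know of no previous exponential lower bound for general nonlinear MSR codes.

### Results

**Theorem 1.** Every linear MSR code satisfies the following.

* **(a)** $\ell\ge r^{(k-1)/(2r)}$.
* **(b)** $\ell\ge r^{(1-\varepsilon_r)(k-1)/r}$, where $\varepsilon_r$ depends only on $r$ and $\varepsilon_r=O\big(\sqrt{\log\log r/\log r}\big)$ as $r\to\infty$.

**Theorem 2.** There is an absolute constant $c>0$ with the following property. Given any MSR code, linear or not, put $\ell=\log_{p_0}|\Sigma|$, where $p_0$ is the least prime factor of $|\Sigma|$. Then $\ell\ge r^{ck/r}$. In particular, each node stores at least $r^{ck/r}$ bits.

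For $\Sigma=\mathbb F_p^\ell$ with $p$ prime, the $\ell$ of Theorem 2 is the usual sub-packetization. The theorems have the following consequences.

* Part (a) improves the known bound for every $r\ge2$. For $k\ge r$ it shows that the optimal $\log\ell$ is $\Theta(\frac kr\log r)$.
* Part (b) gives $k\le(1+o(1))(r+1)\log_r\ell$ as $r\to\infty$, uniformly in $\ell$. This is the asymptotic form of the conjecture.
* At a fixed rate $R=k/n$, part (b) gives $\ell\ge n^{R/(1-R)-o(1)}$. The recent all-node codes of [15] have $\ell=\Theta(r^2)$ for $k=2r+1$ and $\ell=\Theta(r^3)$ for $k=3r+1$. Both exponents are therefore optimal.
* By puncturing, all the bounds hold for codes with optimal repair from any $d'>k$ helpers, with $r$ replaced by $d'-k+1$.

We do not prove the exact conjecture for fixed $r$. For example, at $r=2$ we obtain $k\le4\log_2\ell+1$, while the conjectured coefficient is $3$. The constants in Theorems 1(b) and 2 are not optimized.

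### Method

The proofs in [2, 4] count linear maps that satisfy one constraint for each node. We count such maps into a quotient of maximal slope, in the sense of Harder and Narasimhan. This gives Theorem 1(a) in Section 3. A factor 2 is lost because the space of maps can have dimension $\ell^2$.

To remove that factor, we delete constraints at random (Sections 4 and 5). A suitable size of the space of maps grows exponentially in the number of deletions, until the slope of the remaining constraints collapses. A tail bound for this collapse then gives Theorem 1(b).

The same argument applies to nonlinear maps, provided we can bound the dimension of the space they form. Section 6 does this using a loop structure that the code induces on its alphabet.

## 2. From codes to frames

A *frame* consists of:

* a finite set $Q$ with $|Q|\ge2$ and a base point $o$;
* equivalence relations $\sim_i$ on $Q$, for $i$ in a finite set $I$;
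* permutations $\Phi_{i,1}=\mathrm{id},\Phi_{i,2},\dots,\Phi_{i,r}$ of $Q$ fixing $o$, for each $i\in I$.

Writing $[x]_i$ for the $\sim_i$-class of $x$, we require two properties.

**(F1)** $\Phi_{i,a}$ preserves $\sim_j$ whenever $j\ne i$.

**(F2)** The map $x\mapsto([\Phi_{i,a}x]_i)_{a=1}^r$ is a bijection from $Q$ onto $(Q/{\sim_i})^r$.

We write $\kappa=|I|$, $\mu=\kappa/r$ and $K_i=[o]_i$.

The frame is *linear* if $Q=\mathbb F^\ell$, $o=0$, the $\Phi_{i,a}$ are linear, and $\sim_i$ is congruence modulo a subspace. Linear frames are the duals of the MSR subspace families of [2].

A *loop* is a set with a multiplication that has an identity and whose left and right translations are bijective. A frame is a *loop frame* if $Q$ is a loop with identity $o$ and each $\sim_i$ is compatible with multiplication.

The linear case of the next lemma is from [14].

**Lemma 3.** A linear MSR code gives a linear frame on $\Sigma$ with $\kappa=k-1$. Any MSR code gives a loop frame on $\Sigma$ with $\kappa=k-2$. In both cases $\ell\ge r$.

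*Proof.* Let $i\le k$, and fix the contents of any $k-1$ other nodes. Then $c_i$ still ranges over $\Sigma$, and it is determined by the messages of the remaining $r$ nodes. So the product of any $r$ of the numbers $|h_{ji}(\Sigma)|$ is at least $|\Sigma|$. Equality in the cut-set bound forces all these products to equal $|\Sigma|$. Since $r<n-1$, every $h_{ji}$ takes exactly $|\Sigma|^{1/r}$ values. In particular $\ell\ge r$.

For $c\in\Sigma^k$, let $P_a(c)$ be the content of node $k+a$. With the other coordinates of $c$ fixed, the map
$$c_i\mapsto\big(h_{k+a,i}(P_a(c))\big)_{a=1}^r$$
is injective, hence a bijection onto $\prod_a h_{k+a,i}(\Sigma)$. Its inverse is the repair procedure, which sees the fixed coordinates only through their messages. Therefore
$$h_{k+a,i}(P_a(c))\ \text{ depends only on } c_i \text{ and on the } h_{ji}(c_j)\text{ with } j\le k,\ j\ne i. \tag{1}$$

Relabel the alphabet at each node so that $(o,\dots,o)$ is a codeword. Let $x^{(j)}\in\Sigma^k$ have $x$ in position $j$ and $o$ elsewhere. By the MDS property, $\Phi_{j,a}(x)=P_a(x^{(j)})$ is a permutation fixing $o$. Relabel the first $k$ nodes so that $\Phi_{j,1}=\mathrm{id}$ for all $j$. Then relabel nodes $k+2,\dots,n$ so that $\Phi_{k,a}=\mathrm{id}$ for all $a$. For a linear code, take $o=0$; the relabelings are then linear.

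Let $i\le k-1$. By (1), $h_{k+1,i}$ is a function of $h_{ji}$ for each $j\le k$ with $j\neq i$, and each $h_{k+a,i}$ is a function of $h_{ki}$. These functions all take the same number of values, so they have the same fibres. Let these fibres be the classes of $\sim_i$. Then (1) gives (F1), and the bijection above gives (F2).

Finally, $xy=P_1(o,\dots,o,x,y)$ defines a loop with identity $o$. By (1), its multiplication is compatible with $\sim_i$ for $i\le k-2$. ∎

## 3. Test spaces and the proof of Theorem 1(a)

A *test space* is a finite-dimensional vector space $E$ over a finite field, together with subspaces $E_i$ for $i\in I$. Let $\pi_i:E\to E/E_i$ be the projection, and put $E_R=\bigcap_{i\in R}E_i$, with $E_\emptyset=E$. The *support* of $v\in E$ is $\{i:\pi_iv\ne0\}$.

For $S\subseteq I$ and a subspace $Y\subseteq E$, put
$$w_S(Y)=\sum_{i\in S}\dim\pi_iY .$$
We say that $E$ has *slope at least $\nu$ on $S$* if $w_S(Y)\ge\nu\dim Y$ for every subspace $Y$. In that case the support of each nonzero vector contains at least $\nu$ elements of $S$. Deleting one index from $S$ lowers the slope by at most 1.

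The slope condition passes to any subspace $Y\subseteq E$, with $Y_i=Y\cap E_i$. It also passes to direct sums. Indeed, if $Y\subseteq E\oplus E'$ has projection $Y'$ to $E'$, then $w_S(Y)\ge w_S(Y\cap E)+w_S(Y')$.

From now on, all functions from $Q$ to a vector space are required to vanish at $o$. A function $f:Q\to E$ *respects $i$* if $\pi_if$ is constant on $\sim_i$-classes. It respects $S$ if it respects every $i\in S$. By (F1), if $f$ respects $S$ then $f\circ\Phi_{i,a}$ respects $S\setminus\{i\}$.

Suppose that $f_1,\dots,f_r$ respect $i$ and that $\sum_a\pi_if_a\circ\Phi_{i,a}=0$. By (F2), we can prescribe one class $[\Phi_{i,a}x]_i$ freely while making all the others $[o]_i$. Hence every $\pi_if_a=0$. For vector spaces $F,F'$ of functions, this gives:
$$\text{if } F \text{ respects } i\text{ and } F\circ\Phi_{i,a}\subseteq F' \text{ for all } a,\quad\text{then}\quad r\dim\pi_iF\le\dim\pi_iF'. \tag{2}$$

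**Lemma 4.** A linear frame has a nonzero quotient $E$ of $Q$ that has slope at least $\mu$ on $I$, where $E_i$ is the image of $K_i$. The projection $f_0:Q\to E$ respects $I$.

*Proof.* Choose a nonzero quotient maximizing $\mu'=w_I(E)/\dim E$. Each $K_i$ has codimension $\ell/r$, so $\mu'\ge\mu$. For every subspace $Y\subseteq E$,
$$w_I(Y)=w_I(E)-w_I(E/Y)\ge\mu'\dim E-\mu'\dim(E/Y)=\mu'\dim Y .$$
The last assertion is immediate. ∎

*Proof of Theorem 1(a).* Take $E$ from Lemma 4. Let $R$ contain each index independently with probability $1-q$, and put $\varphi(q)=\mathbb E\dim E_R$. Differentiating gives
$$q\varphi'(q)=\mathbb E\sum_{i\notin R}\big(\dim E_R-\dim E_{R\cup \{i\}}\big)=\mathbb E\,w_I(E_R)\ge\mu\varphi(q).$$
So $q^{-\mu}\varphi(q)$ is nondecreasing, and $\varphi(q)\le q^\mu\dim E\le q^\mu\ell$.

We now use a recursion of the kind in [2, 4]. For disjoint $S$ and $R$, let $\mathcal L(S,R)$ be the space of linear maps $Q\to E_R$ that respect $S$. Let $i\notin S\cup R$. The kernel of $\pi_i$ on both $\mathcal L(S,R)$ and $\mathcal L(S\cup\{i\},R)$ is $\mathcal L(S,R\cup\{i\})$. So (2) gives
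$$\dim\mathcal L(S\cup\{i\},R)\le\tfrac1r\dim\mathcal L(S,R)+\big(1-\tfrac1r\big)\dim\mathcal L(S,R\cup\{i\}).$$
Apply this to each index in turn. Since $f_0\in\mathcal L(I,\emptyset)$ and $\dim\mathcal L(\emptyset,R)=\ell\dim E_R$, we obtain
$$1\le\dim\mathcal L(I,\emptyset)\le\ell\,\varphi(1/r)\le\ell^2r^{-\mu}.$$
As $\mu=(k-1)/r$, this is the claim. ∎

## 4. Three facts about slopes

The first fact is a special case of the tensor product theorem for multifiltered vector spaces, which says that the maximal slope is additive under tensor products. It is due to Faltings and Wüstholz [9]. See André [3, Theorem 0.7] for a proof in every characteristic.

**Lemma 5.** Let $A_i\subseteq A$ and $B_i\subseteq B$ be finite families of subspaces of finite-dimensional spaces. Suppose that $\sum_i\dim(Y\cap A_i)\le\alpha\dim Y$ for all subspaces $Y\subseteq A$, and that $\sum_i\dim(Y\cap B_i)\le\beta\dim Y$ for all subspaces $Y\subseteq B$. Then every subspace $Y\subseteq A\otimes B$ satisfies
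$$\sum_i\dim\big(Y\cap(A_i\otimes B+A\otimes B_i)\big)\le(\alpha+\beta)\dim Y.$$

The second fact is the entropy form of the Brascamp–Lieb inequality for finite abelian groups (see [6]). We include the standard doubling proof. The letter $H$ denotes Shannon entropy.

**Lemma 6.** Let $E$ have slope at least $\nu$ on $S$, and let $X$ be an $E$-valued random variable. Suppose that $X$ is uniform on a subspace, or that the field is prime. Then $\sum_{i\in S}H(\pi_iX)\ge\nu H(X)$.

*Proof.* The first case is the definition of slope. For the second, put $\Delta(X)=\nu H(X)-\sum_{i\in S}H(\pi_iX)$. Among the distributions maximizing $\Delta$, choose one of largest entropy, and let $X,X'$ be independent samples from it.

The chain rule and the inequality $H(\pi_iX\mid X+X')\le H(\pi_iX\mid\pi_i(X+X'))$ give
$$2\Delta(X)\le\Delta(X+X')+\mathbb E_z\,\Delta(X\mid X+X'=z).$$
So $X+X'$ also maximizes $\Delta$, and therefore $H(X+X')=H(X)$. This means that $X+X'$ is independent of $X'$. The law of $X$ is then invariant under differences of points of its support, so $X$ is uniform on a coset of a subgroup. That subgroup is a subspace, and hence $\Delta(X)\le0$. ∎

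The third fact says that a few random deletions rarely destroy the slope.

**Lemma 7.** Let $E$ have dimension $d$ and slope at least $\mu=\kappa/r\ge1$ on $I$, and let $0<\epsilon\le1/6$. Form $S_m$ by deleting from $I$ a sequence of $m$ independent uniform indices, with repetitions allowed. The probability that $E$ fails to have slope at least $\epsilon\mu$ on $S_m$ is at most
$$\frac{3d}{\epsilon}\Big(\frac{11m}{\epsilon\kappa}\Big)^{(1-3\epsilon)\mu}.$$

*Proof.* For $t\ge0$ put $\Theta_S(t)=\max_Y\big(t\dim Y-w_S(Y)\big)$. Then $0\le\Theta_S(t)\le td$.

Fix $t\le\mu$, and let $Y^*$ maximize $g(Y)=(t+1)\dim Y-w_S(Y)$. Since $g$ is supermodular, every subspace $Y$ satisfies $g(Y)\le g(Z)$, where $Z=Y\cap Y^*$. For $j\in S$ it follows that
$$t\dim Y-w_{S\setminus\{j\}}(Y)=g(Y)-\dim(Y\cap E_j)\le g(Z)-\dim(Z\cap E_j)\le\Theta_S(t)+\dim\pi_jY^*.$$
Maximize over $Y$, sum over $j$, and use $g(Y^*)\ge0$. This gives
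$$\sum_{j\in S}\big(\Theta_{S\setminus\{j\}}(t)-\Theta_S(t)\big)\le w_S(Y^*)\le2\mu\dim Y^*\le\frac{2\mu}{\epsilon}\,\Theta_S(t+1+\epsilon).$$
Thus, for $t\le\mu$, the expectations $\theta_m(t)=\mathbb E\,\Theta_{S_m}(t)$ satisfy
$$\theta_0(t)=0,\qquad \theta_{m+1}(t)\le\theta_m(t)+\frac{2}{\epsilon r}\,\theta_m(t+1+\epsilon).$$

Put $t_j=2\epsilon\mu+j(1+\epsilon)$, and let $s$ be the least integer with $t_s>\mu$. Then $s\ge(1-3\epsilon)\mu\ge\mu/2$ and $t_s\le3\mu$. Induction on $j$ gives
$$\theta_m(t_{s-j})\le3\mu d\binom mj\Big(\frac2{\epsilon r}\Big)^j\qquad(0\le j\le s).$$
If the slope condition fails on $S_m$, then $\Theta_{S_m}(t_0)\ge\epsilon\mu$. By Markov's inequality and $\binom ms\le(em/s)^s$, this has probability at most $\frac{3d}\epsilon\big(\frac{11m}{\epsilon\kappa}\big)^s$. That proves the lemma when $11m\le\epsilon\kappa$. Otherwise the stated bound exceeds 1. ∎

## 5. The growth argument and the proof of Theorem 1(b)

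We work in either of two settings.

* **Linear setting.** The frame and all functions are $\mathbb F$-linear, and entropy is taken to base $|\mathbb F|$.
* **General setting.** The test space is over a prime field, functions are arbitrary, and entropy is taken to base $p_0$.

Let $\xi$ be uniform on $Q$. In both settings $H(\xi)=\ell$. Write $H(f)=H(f(\xi))$. For a vector space $F$ of functions, let $H(F)$ be the entropy of $(f(\xi))_{f\in F}$.

Fix a real number $b\ge2$, and define
$$c_F(u)=\min\{\dim(F/G): G\subseteq F\text{ a subspace},\ H(G)\le u\},\qquad \|F\|=\Big(\int_0^\infty c_F(u)\,d(u^{b-1})\Big)^{1/b}.$$
The size $\|F\|$ interpolates between entropy and dimension. It is positive when $F\ne0$, and
$$\|\langle f\rangle\|^b=H(f)^{b-1},\qquad\|F\|^b\le\ell^{b-1}\dim F. \tag{3}$$

**Lemma 8.** If $E$ has slope at least $\nu>0$ on $S$, then every space $F$ of functions $Q\to E$ satisfies
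$$\sum_{i\in S}\|\pi_iF\|\ge\frac\nu2\|F\|.$$

*Proof.* All sums are over $i\in S$. We first show that, for any numbers $u_i\ge0$,
$$c_F\Big(\frac2\nu\sum u_i\Big)\le\frac2\nu\sum c_{\pi_iF}(u_i). \tag{4}$$
Choose subspaces $F_i\subseteq F$ of codimension $c_{\pi_iF}(u_i)$ with $H(\pi_iF_i)\le u_i$. Then choose a subspace $G\subseteq F$ maximizing
$$\sum\dim\big(F/(G+F_i)\big)-\frac\nu2\dim(F/G).$$
Comparison with $G=F$ shows that $\dim(F/G)$ is at most the right side of (4).

Put $G_i=G\cap F_i$. Comparison with a subspace $G'\subseteq G$ gives
$$\sum\dim\big(G/(G'+G_i)\big)\le\frac\nu2\dim(G/G').$$
Dually, $\sum\dim(Y\cap G_i^\perp)\le\frac\nu2\dim Y$ for every subspace $Y\subseteq G^*$. Apply Lemma 5 with $\alpha=\nu/2$ and $\beta=|S|-\nu$. It shows that $\operatorname{Hom}(G,E)=G^*\otimes E$, with the subspaces $G_i^\perp\otimes E+G^*\otimes E_i$, has slope at least $\nu/2$ on $S$.

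The $i$-th quotient of this test space is $\operatorname{Hom}(G_i,E/E_i)$. Apply Lemma 6 to the random element $f\mapsto f(\xi)$ of $\operatorname{Hom}(G,E)$, which in the linear setting is uniform on a subspace. We get
$$\frac\nu2H(G)\le\sum H(\pi_iG_i)\le\sum u_i .$$
This proves (4).

We may assume $F\ne0$, so that $\sigma=\frac2\nu\sum\|\pi_iF\|$ is positive. Put $u_i=v\|\pi_iF\|$ in (4) and integrate against $d(v^{b-1})$. The result is $\sigma^{1-b}\|F\|^b\le\sigma$, that is, $\|F\|\le\sigma$. ∎

**Lemma 9.** Suppose that $F$ respects $i$, and put $F^{+i}=\sum_{a=1}^rF\circ\Phi_{i,a}$. Then
$$\|F^{+i}\|^b\ge\|F\|^b+\Big(\frac{r-1}2\|\pi_iF\|\Big)^b.$$

*Proof.* Let $G\subseteq F^{+i}$ be a subspace with $H(G)\le u$. Define
$$G_a=\Big\{f\in F:\ f\circ\Phi_{i,a}\in G+\sum_{a'<a}F\circ\Phi_{i,a'}\Big\}.$$
Adding the spaces $F\circ\Phi_{i,a}$ to $G$ one at a time shows that
$$\dim(F^{+i}/G)=\sum_{a=1}^r\dim(F/G_a).$$
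Since $G_1=F\cap G$, the first term is at least $c_F(u)$.

Let $X=(\pi_ig(\xi))_{g\in G}$ and $\eta_a=[\Phi_{i,a}\xi]_i$. The $\eta_a$ are independent by (F2). The tuple $(\pi_if(\Phi_{i,a}\xi))_{f\in G_a}$ has entropy $H(\pi_iG_a)$. It is a function of $\eta_a$, and it is also a function of $(X,\eta_1,\dots,\eta_{a-1})$. The chain rule for mutual information therefore gives
$$u\ge H(X)\ge\sum_a \mathrm I(X;\eta_a\mid\eta_1,\dots,\eta_{a-1})\ge\sum_aH(\pi_iG_a).$$

So at least $(r-1)/2$ of the indices $a\ge2$ have $H(\pi_iG_a)\le2u/(r-1)$. For each of them, $\dim(F/G_a)\ge c_{\pi_iF}(2u/(r-1))$. Hence
$$c_{F^{+i}}(u)\ge c_F(u)+\frac{r-1}2\,c_{\pi_iF}\Big(\frac{2u}{r-1}\Big).$$
Integrating against $d(u^{b-1})$ completes the proof. ∎

**Proposition 10.** Let $E$ have dimension $d$ and slope at least $\mu=\kappa/r\ge1$ on $I$. Let $f_0:Q\to E$ be nonzero and respect $I$. Let $0<\epsilon\le1/6$, and put $\gamma=(\epsilon/8)^b/(2b)$.

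Call $S\subseteq I$ *good* if $E$ has slope at least $\epsilon\mu$ on $S$. Suppose that, for every good $S$, the functions respecting $S$ form a space of dimension at most $M$. Then for every integer $m\ge0$,
$$\frac{H(f_0)}{\ell\,(rM)^{1/b}}\ \le\ e^{-\gamma m}+\frac{3d}{\epsilon}\Big(\frac{11m}{\epsilon\kappa}\Big)^{(1-3\epsilon)\mu}. \tag{5}$$

*Proof.* Start with $S_0=I$ and $F_0=\langle f_0\rangle$. At each step choose $i\in I$ uniformly at random and put $S_{t+1}=S_t\setminus\{i\}$. Put $F_{t+1}=F_t^{+i}$ if $i\in S_t$, and $F_{t+1}=F_t$ otherwise. Then $F_t$ respects $S_t$ for every $t$.

Suppose that $S_t$ is good. Put $z_i=\frac{r-1}2\|\pi_iF_t\|/\|F_t\|$ for $i\in S_t$, and $z_i=0$ for the other indices. By Lemma 8, the average of $z_i$ over $I$ is at least $(r-1)\epsilon\mu/(4\kappa)\ge\epsilon/8$. The function $z\mapsto(1+z^b)^{1/b}$ is convex and increasing. By Lemma 9, conditionally on the first $t$ steps,
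$$\mathbb E\|F_{t+1}\|\ge\big(1+(\epsilon/8)^b\big)^{1/b}\|F_t\|\ge e^\gamma\|F_t\|.$$

Let $\tau$ be the first $t$ such that $t=m$ or $S_t$ is not good. Up to time $\tau$, the process $e^{-\gamma t}\|F_t\|$ is a submartingale. Each step multiplies the dimension by at most $r$, so $\dim F_\tau\le rM$. Optional stopping and (3) give
$$H(f_0)^{1-1/b}\le\ell^{1-1/b}(rM)^{1/b}\big(e^{-\gamma m}+\Pr[\tau<m]\big).$$
If $\tau<m$, then $S_m$ is not good. So Lemma 7 and the inequality $H(f_0)\le\ell$ give (5). ∎

*Proof of Theorem 1(b).* By part (a), we may assume that $r$ is large. Let $\mu=(k-1)/r$. Since $\ell\ge r$, we may also assume that $\mu\ge1$ and $\ell\le r^\mu$.

Take $E$ and $f_0$ from Lemma 4, so that $H(f_0)=d$. Apply Proposition 10 in the linear setting, with
$$M=\ell^2,\qquad\epsilon=\sqrt{\frac{\ln\ln r}{\ln r}},\qquad b=\frac1\epsilon,\qquad m=\Big\lceil\frac{3\mu\ln r}\gamma\Big\rceil.$$
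The left side of (5) is at least $d\ell^{-1-3\epsilon}$, while $e^{-\gamma m}\le\ell^{-3}\le\frac12d\ell^{-1-3\epsilon}$. The factor $d$ cancels, leaving
$$\ell^{-1-3\epsilon}\le\frac6\epsilon\Big(\frac Br\Big)^{(1-3\epsilon)\mu},\qquad\text{where } B=\frac{44\ln r}{\epsilon\gamma}.$$
Both $\ln B$ and $\ln(6/\epsilon)$ are $O(\epsilon^{-1}\ln\ln r)=O(\epsilon\ln r)$. Taking logarithms and using $\mu\ge1$ gives $\log_r\ell\ge(1-O(\epsilon))\mu$, with an absolute implied constant. ∎

## 6. Nonlinear codes

Fix a loop frame, and put $\ell=\log_{p_0}|Q|$ and $\lambda=\log_r\ell\ge1$. To use Proposition 10, we must construct a test space and bound $M$. The use of central subloops and absorbing functions below is modelled on commutator theory in universal algebra (see [1]), but we need no results from that theory.

We use these standard facts about finite loops [5].

* The equivalence relations compatible with multiplication are the congruences modulo normal subloops. They are also compatible with division. In particular, each $K_i$ is normal.
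* The orders of normal subloops and of quotients divide the order of the loop.
* If $A$ and $B$ are normal, then so are $A\cap B$ and $AB$. They give the meet and the join of the two equivalence relations, and $|AB|\,|A\cap B|=|A|\,|B|$.
* The *centre* consists of the elements that commute and associate with all elements. It is an abelian group, and each of its subgroups is normal.

### 6.1 Homomorphisms and a test space

**Lemma 11.** If $J\subseteq I$ and $|J|>\lambda$, then $\prod_{i\in J}K_i=Q$.

*Proof.* Put $Q_J=Q/\prod_{i\in J}K_i$, and let $i\in J$. By (F1), $x\mapsto(\Phi_{i,a}x)_a$ induces a map $Q_{J\setminus\{i\}}\to Q_J^r$. By (F2), this map is onto. Induction gives $|Q|\ge|Q_J|^{r^{|J|}}$. If $Q_J$ is nontrivial, then $|Q_J|\ge p_0$, and so $\ell\ge r^{|J|}$. ∎

A permutation $g$ of $Q$ acts on functions by $f^g=f\circ g-f(g(o))$.

**Lemma 12.** Let $E$ be a test space over $\mathbb F_p$ in which the support of every nonzero vector contains more than $\lambda$ elements of $S$. Let $\Gamma$ be a group of permutations of $Q$ that contains all left and right translations and preserves $\sim_i$ for each $i\in S$. Then every minimal nonzero $\Gamma$-invariant space $F$ of functions respecting $S$ consists of homomorphisms $Q\to(E,+)$.

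*Proof.* Let
$$N=\{y\in Q: f(yx)=f(y)+f(x)\text{ for all } f\in F,\ x\in Q\}.$$
More than $\lambda$ indices $i\in S$ satisfy $\pi_iF\ne0$. For each of them, the kernel of $\pi_i$ on $F$ is a proper invariant subspace, so it is zero. If $y\in K_i$ and $f\in F$, the function $x\mapsto f(yx)-f(y)-f(x)$ belongs to that kernel. Thus $K_i\subseteq N$.

Now let $y,z\in N$, $x\in Q$ and $f\in F$. The function $f'(v)=f(vx)-f(x)$ lies in $F$, so
$$f((yz)x)-f(x)=f'(yz)=f'(y)+f'(z)=f(y)+f(z)=f(yz).$$
Hence $N$ is closed under multiplication, and Lemma 11 gives $N=Q$. ∎

Let $p$ divide $|Q|$. Any $s$ linearly independent homomorphisms $Q\to\mathbb F_p$ map $Q$ onto $\mathbb F_p^s$, so $s\le\ell$. Consequently,
$$\dim\{f:Q^j\to E\ :\ f\text{ is a homomorphism in each variable}\}\le\ell^j\dim E. \tag{6}$$

**Lemma 13.** Suppose that $\mu>\lambda$. Then for some prime $p$ dividing $|Q|$, there is a test space $E$ over $\mathbb F_p$ with $\dim E\le\ell$ and slope at least $\mu$ on $I$. There is also a function $f_0:Q\to E$ that respects $I$ and has $H(f_0)\ge1$.

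*Proof.* Choose a nontrivial quotient $W$ of $Q$ maximizing $\sum_i\log|W/W_i|\big/\log|W|$, where $W_i$ is the image of $K_i$. The choice $W=Q$ gives the value $\mu$. As in Lemma 4, every normal subloop $A$ of $W$ therefore satisfies
$$\sum_i\log|A/(A\cap W_i)|\ge\mu\log|A|. \tag{7}$$

Let $Z$ be the centre of $W$. We claim that there is a nonconstant map $f:W\to Z$ with $f(o)=o$ that preserves every congruence of $W$. If $Z=W$, take the identity map.

Otherwise, let $A$ be minimal among the normal subloops not contained in $Z$, and pick $z\in A\setminus Z$. For a suitable $y\in W$, one of the expressions
$$(zx)/(xz),\qquad((zx)y)/(z(xy)),\qquad((xz)y)/(x(zy)),\qquad((xy)z)/(x(yz))$$
is not identically $o$ as a function of $x$. Call it $f(x)$. This map preserves congruences, sends $o$ to $o$, and takes values in $A$.

By (7), at least $\mu>\lambda$ indices satisfy $A\not\subseteq W_i$. For each of them, $A\cap W_i\subseteq Z$ by the minimality of $A$. If $x\equiv x'$ modulo such a $W_i$, then $f(x)\equiv f(x')$ modulo both $W_i$ and $A$, and hence modulo $Z$. By Lemma 11, the join of these congruences has a single class. So $f$ is constant modulo $Z$, which proves the claim.

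Write $Z$ additively. Replace $f$ by an integer multiple that has prime order $p$ in the group of maps $W\to Z$. Put $E=\{v\in Z:pv=0\}$ and $E_i=E\cap W_i$. Then $\dim E\le\ell$. Every subspace of $E$ is normal in $W$, so (7) gives slope at least $\mu$.

Composing $f$ with $Q\to W$ gives a nonzero function $Q\to E$ that respects $I$. Apply Lemma 12, with $\Gamma$ generated by the translations. It yields a nonzero homomorphism $f_0$ respecting $I$, and $H(f_0)\ge\log_{p_0}p\ge1$. ∎

### 6.2 Bounding the space of functions

Call $f:Q^j\to E$ *absorbing* if it vanishes whenever one of its arguments is $o$. Say that it respects $S$ if it does so in each variable separately.

**Proposition 14.** Suppose that $\mu\ge1200\lambda$, and let $E$ be as in Lemma 13. Suppose that $E$ has slope at least $\nu=\mu/6$ on $S$. Put $D=\lceil8\ln(6r)\rceil$. Then every absorbing function $Q^D\to E$ that respects $S$ is zero.

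*Proof.* Suppose that $f$ is a nonzero function of this kind. Note that $\nu\ge200\lambda$.

**Step 1: we may assume that $f$ is a homomorphism in each variable.** Consider the absorbing functions that respect $S$ and are homomorphisms in the first $j-1$ variables. View them as functions of the $j$-th variable with values in the test space $E^{Q^{D-1}}$, a direct sum of copies of $E$. They form a space invariant under the group generated by the translations. If this space is nonzero, Lemma 12 gives a nonzero member that is also a homomorphism in the $j$-th variable. Now use induction on $j$.

**Step 2: a test space in which all supports are large.** For $x_1,\dots,x_j\in Q$, let $T_j$ be the intersection of $S$ with the support of the vector $f(x_1,\dots,x_j,\cdot)\in E^{Q^{D-j}}$. Choose $x_1,\dots,x_D$ in turn, each time minimizing $|T_j|$ subject to this vector being nonzero. Then
$$\kappa\ge|T_0|\ge\dots\ge|T_D|\ge\nu=\kappa/(6r).$$
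Since $(7/8)^D\le1/(6r)$, some $j$ has $|T_j|\ge\frac78|T_{j-1}|$.

Put $J=T_{j-1}$ and $g(x)=f(x_1,\dots,x_{j-1},x,\cdot)$. Then $g$ is a nonzero homomorphism that respects $J$. Its image $Y$ is a subspace of $E^{Q^{D-j}}$, and as a test space it has three properties.

* $\dim Y\le\ell$.
* $Y$ has slope at least $\nu$ on $J$, because $\pi_iY=0$ for $i\in S\setminus J$.
* Each nonzero vector of $Y$ lies in $Y_i$ for at most $|J|/8$ indices $i\in J$, by the choice of $x_j$.

**Step 3: $|J|\le96\ln\ell$.** For $B\subseteq J$, let $\Gamma_B$ be the group generated by the $\Phi_{i,a}$ with $i\in B$. For disjoint $A,B,R\subseteq J$, let $\mathcal L(A,B,R)$ be the space of functions $u:Q\to Y_R$ such that $u$ respects $A$ and $u\circ\phi$ is a homomorphism for every $\phi\in\Gamma_B$.

Let $\mathcal L=\mathcal L(A,B,R)$, and let $i\in J\setminus(A\cup B\cup R)$. Let $\mathcal L_1,\mathcal L_2,\mathcal L_3$ be the subspaces of $\mathcal L$ obtained by adding $i$ to $A$, $B$, $R$ respectively. The kernel of $\pi_i$ on $\mathcal L$ is $\mathcal L_3$, and $\mathcal L_2$ is closed under composition with each $\Phi_{i,a}$. Apply (2) with $F=\mathcal L_1\cap\mathcal L_2$ and $F'=\mathcal L$. Since $r\ge2$, it gives
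$$\dim(\mathcal L_1\cap\mathcal L_2)\le\tfrac12(\dim\mathcal L+\dim\mathcal L_3).$$
It follows that
$$\tfrac12\dim\mathcal L_1+\tfrac12\dim\mathcal L_2\le\tfrac34\dim\mathcal L+\tfrac14\dim\mathcal L_3 .$$

Now let $A$ be a uniformly random subset of $J$, and let $R$ contain each element of $J$ independently with probability $1/4$. Applying the last inequality to each index in turn gives
$$\mathbb E\dim\mathcal L(A,J\setminus A,\emptyset)\le\mathbb E\dim\mathcal L(\emptyset,\emptyset,R)\le\ell^2\Pr\big[|R|\le|J|/8\big]\le\ell^2e^{-|J|/32}. \tag{8}$$
Here we used (6), the fact that $Y_R=0$ when $|R|>|J|/8$, and Hoeffding's inequality.

With probability at least $1/2$ we have $|A|\ge|J|/2$. The support of each nonzero vector of $Y$ then contains at least $3|J|/8\ge3\nu/8>\lambda$ elements of $A$. Let $\Gamma$ be generated by the translations and $\Gamma_{J\setminus A}$. The functions $Q\to Y$ respecting $A$ form a $\Gamma$-invariant space that contains $g$. By Lemma 12, any minimal nonzero invariant subspace lies in $\mathcal L(A,J\setminus A,\emptyset)$.

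So the left side of (8) is at least $1/2$. Hence $|J|\le32\ln(2\ell^2)\le96\ln\ell$.

**Step 4: entropy grows too quickly.** We construct sets $J_t\subseteq J$ of size $|J|-t$ and functions $u_t:Q\to Y^{r^t}$ that respect $J_t$. Start with $J_0=J$ and $u_0=g$, so that $H(u_0)\ge1$.

If $t\le\nu/2$, then $Y^{r^t}$ has slope at least $\nu/2$ on $J_t$. By Lemma 6, some $i\in J_t$ has $H(\pi_iu_t)\ge\frac{\nu}{2|J|}H(u_t)$. Put $J_{t+1}=J_t\setminus\{i\}$ and $u_{t+1}=(u_t\circ\Phi_{i,a})_{a=1}^r$. By (F2), the variables $\pi_iu_t(\Phi_{i,a}\xi)$ are independent. Together with Step 3, this gives
$$\frac{H(u_{t+1})}{H(u_t)}\ge\frac{r\nu}{2|J|}\ge\frac{r\nu}{192\lambda\ln r}\ge\frac r{\ln r}\ge\sqrt r .$$
After $\lfloor\nu/2\rfloor+1$ steps we obtain $\ell\ge r^{\nu/4}$. This contradicts $\nu\ge200\lambda$. ∎

**Corollary 15.** Under the hypotheses of Proposition 14, the functions $Q\to E$ that respect $S$ form a space of dimension at most $\ell^{126\log_2r}$.

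*Proof.* Let $V_j$ be the space of absorbing functions $Q^j\to E$ that respect $S$. For each of the $j$ variables, the operation
$$f\mapsto f(\dots,xy,\dots)-f(\dots,x,\dots)-f(\dots,y,\dots)$$
is a linear map $V_j\to V_{j+1}$. By (6), the common kernel of these $j$ maps has dimension at most $\ell^{j+1}$. Thus
$$\dim V_j\le\ell^{j+1}+j\dim V_{j+1}.$$
Since $V_D=0$, we get $\dim V_1\le(D\ell)^D$. Finally $D\le21\log_2r\le r^5\le\ell^5$, so $(D\ell)^D\le\ell^{6D}\le\ell^{126\log_2r}$. ∎

### 6.3 Proof of Theorem 2

Take the loop frame from Lemma 3, so that $\mu=(k-2)/r$. Since $k/r\le\mu+1$ and $\lambda\ge1$, it suffices to prove $\mu=O(\lambda)$. We may therefore assume $\mu\ge1200\lambda$.

Take $E$ and $f_0$ from Lemma 13. Apply Proposition 10 in the general setting, with
$$\epsilon=\frac16,\qquad b=2+\frac{\log_2r}{24},\qquad M=\ell^{126\log_2r},\qquad m=\Big\lfloor\frac{\mu\sqrt r}{66}\Big\rfloor .$$
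Corollary 15 justifies this value of $M$. With absolute positive constants $C,c_1,c_2$, we have:

* $(rM)^{1/b}\le\ell^C$;
* $\gamma=48^{-b}/(2b)\ge c_1r^{-1/4}$, because $\log_248<6$;
* $m\ge\mu\sqrt r/132$, and hence $\gamma m\ge c_2\mu\ln r$;
* $11m/(\epsilon\kappa)\le r^{-1/2}$.

Since $H(f_0)\ge1$ and $d\le\ell$, inequality (5) becomes
$$\ell^{-C-1}\le r^{-c_2\mu}+18\,\ell\,r^{-\mu/4}.$$
As $\ell\ge2$, this gives $\ell^{C+7}\ge r^{\min(c_2,1/4)\mu}$. Thus $\mu=O(\lambda)$, as required. ∎
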